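\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cP}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TopO}{\mathrm{Top}/\mathrm{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\col}{col}

\begin{document}
\title{Rank-one factors, Anosov actions, and exotic tori}
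\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the smooth structure of an arbitrary Anosov action of $\Z^k$ on a torus or nilmanifold. Each maximal rank-one factor of the linearization is a smooth factor, and the action is smoothly affine along the fibers of the product of these factors. This proves the Katok--Spatzier conjecture on infranilmanifolds in its formulation with smooth factors. It also shows that no exotic torus $T^d\#\Sigma$ has a faithful Anosov action of $\Z^2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Rank-one factors}
Let $M$ be a closed smooth manifold homeomorphic to a nilmanifold $G/\Lambda$. Its smooth structure may be exotic. Throughout, smooth means $C^\infty$ and $k\ge2$. A smooth action $\alpha$ of $\Z^k$ on $M$ is \emph{Anosov} if at least one $\alpha(a)$ is an Anosov diffeomorphism. By theorems of Franks, Manning and Walters \cite{Fr,Ma,Wa}, there is then a bi-H\"older homeomorphism
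\[h:M\to G/\Lambda\]
that conjugates $\alpha$ to an affine action, its \emph{linearization}. (See \cite{Hi,Su} for arbitrary smooth structures and \cite[Thm.\ 19.1.2]{KH} for the H\"older property.) We ask how much of this algebraic model is smooth.

A single Anosov diffeomorphism is not rigid, so the answer must involve the quotients on which $\Z^k$ acts virtually through $\Z$. Call a connected subgroup of $G$ \emph{rational} if it meets $\Lambda$ in a lattice. Given $\Delta<\Z^k$ with $\Z^k/\Delta\cong\Z$, let $G_\Delta$ be the smallest invariant rational normal subgroup such that a finite-index subgroup of $\Delta$ acts trivially on $G/G_\Delta\Lambda$. If $G_\Delta\neq G$, then $\Delta$ spans the kernel of a Lyapunov functional. This happens for finitely many subgroups $\Delta_1,\dots,\Delta_m$. Set
\[G_i=G_{\Delta_i},\qquad B_i=G/G_i\Lambda,\qquad N=G_1\cap\dots\cap G_m,\]
with $N=G$ if $m=0$. The $B_i$ are the \emph{maximal rank-one factors} of the linearization. Composing with $h$ gives equivariant maps $\pi_i:M\to B_i$, which a priori are only H\"older.

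\begin{theoremalpha}\label{thm:main}
Let $\alpha$ be an Anosov action of $\Z^k$ on a manifold $M$ homeomorphic to $G/\Lambda$.
\begin{enumerate}
\item[(i)] Each $B_i$ has a smooth structure for which $\pi_i$ is a smooth fiber bundle, and the induced action on $B_i$ is smooth and Anosov. The map
\[\pi=(\pi_1,\dots,\pi_m):M\to B_1\times\dots\times B_m\]
is also a smooth fiber bundle.
\item[(ii)] Identify the universal cover of $M$ with $G$ using $h$. Then right translation is a smooth action of $N$ on it. In particular, $h$ restricts to a diffeomorphism on every fiber of $\pi$.
\end{enumerate}
\end{theoremalpha}

Thus $\alpha$ is an affine extension of a product of rank-one actions. For $m=0$ the theorem says that $h$ is a diffeomorphism. This is the global rigidity theorem of Rodriguez Hertz--Wang \cite{RHW}, which builds on Fisher--Kalinin--Spatzier \cite{FKS}. Our proof does not use it.

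For $m>0$ the earlier results need additional hypotheses. Spatzier--Vinhage \cite{SV} allow rank-one factors in their classification of totally Cartan actions, where the coarse Lyapunov foliations are one-dimensional. Damjanovi\'c--Zhang \cite{DZ} show that a smooth rank-one factor survives $C^1$-small perturbations if some element of the action fixes the base and is Anosov on every fiber. They also report forthcoming work that gives fiberwise smoothness under strong mixing conditions transverse to the factor. Theorem \ref{thm:main} is global and assumes none of these conditions.

\subsection{The Katok--Spatzier conjecture}
A \emph{smooth rank-one factor} of $\alpha$ is an equivariant submersion onto a manifold of positive dimension on which $\Z^k$ acts through a virtually cyclic group. Katok and Spatzier conjectured that an Anosov $\Z^k$-action with no such factor, even after passing to finite covers and finite-index subgroups, is smoothly algebraic; see \cite[\S1]{DZ}. The theorem of \cite{RHW} assumes more, namely that the \emph{linearization} has no rank-one factor. The distinction matters for $\R^k$-actions, where Vinhage \cite{Vi} destroys the smooth rank-one factors of a product by a time change. For $\Z^k$-actions on nilmanifolds the two assumptions turn out to be equivalent.

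\begin{theoremalpha}\label{thm:KS}
Let $\alpha$ be an Anosov action of $\Z^k$ on $M$.
\begin{enumerate}
\item[(i)] Suppose $M$ is homeomorphic to an infranilmanifold. Then $\alpha$ is smoothly conjugate to an affine action, or a finite-index subgroup lifts to an action on a finite cover that has a smooth rank-one factor.
\item[(ii)] Suppose $M$ is homeomorphic to a nilmanifold. Then $\alpha$ has a smooth rank-one factor if and only if its linearization has one. In particular, this is a $C^1$-open property.
\end{enumerate}
\end{theoremalpha}

Part (ii) answers \cite[Question 1]{DZ} on nilmanifolds. Theorem \ref{thm:main} also answers \cite[Question 2]{DZ}, which asks whether the factor $(x,y)\mapsto y$ of the action on $T^2\times T^2$ generated by
\begin{equation}\label{eqn:shear}
(x,y)\mapsto(Ax,Ay)\qquad\text{and}\qquad(x,y)\mapsto(x+Ay,y)
\end{equation}
is stable, where $A$ is hyperbolic. It is stable, and the conjugacy is smooth along its fibers. We prove nothing about manifolds that are not homeomorphic to infranilmanifolds, where the conjecture remains open.

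\subsection{Product structure on tori}
In the absence of Jordan blocks, an action on a torus splits completely.

\begin{theoremalpha}\label{thm:product}
Let $\alpha$ be an Anosov action of $\Z^k$ on a manifold $M$ homeomorphic to $T^d$, and suppose that it acts on $H_1(M;\C)$ by diagonalizable matrices. Then there is an equivariant smooth finite covering
\[M\to T_0\times B_1\times\dots\times B_m,\]
where $T_0$ is a standard torus, possibly a point, with an affine action that has no rank-one factor.
\end{theoremalpha}

Conversely, any affine Anosov action can be multiplied by any finite collection of Anosov diffeomorphisms of tori. So nothing more can be said about the $B_i$ in general.

\subsection{Anosov actions on exotic tori}
Let $\Theta_d$ be the group of homotopy $d$-spheres. For suitable $\Sigma\ne0$ in $\Theta_d$, the exotic torus $T^d\#\Sigma$ has Anosov diffeomorphisms \cite{FJ,FG}. Bustamante--Tshishiku \cite[\S1.2]{BT} point out that no Anosov action of $\Z^2$ on such a manifold is known, and they pose the problem of deciding which linear actions occur as linearizations. Actions without rank-one factor are excluded by \cite{RHW}. Building on \cite{BKKT}, they use their rotation index to exclude further actions when the Milnor--Munkres--Novikov product $\eta\cdot\Sigma$ is not divisible by $2$. We settle the problem for faithful actions, for every $\Sigma$.

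\begin{theoremalpha}\label{thm:exotic}
Let $d\ge7$ and $0\neq\Sigma\in\Theta_d$. Every Anosov action of $\Z^k$ on $T^d\#\Sigma$ has virtually cyclic image. In particular, $T^d\#\Sigma$ has no faithful Anosov action of $\Z^2$.
\end{theoremalpha}

\begin{rmk}
Other exotic tori do have such actions, for instance the product of $T^2$ with an exotic torus that carries an Anosov diffeomorphism. Also, \cite{BT} constructs smooth $\Z^2$-actions on $T^d\#\Sigma$ when the rotation index vanishes. By Theorem \ref{thm:exotic}, the word ``smooth'' can never be improved to ``Anosov'' there.
\end{rmk}

\subsection*{Proof techniques}
The proofs in \cite{FKS,RHW} rest on exponential mixing, which fails in the presence of rank-one factors. We replace it by an elementary estimate (Lemma \ref{lem:apriori}): for smooth maps between contracted leaves that commute with the dynamics, H\"older bounds imply $C^\infty$ bounds. Smoothness therefore passes from periodic leaves to all leaves, and on a periodic leaf normal forms \cite{GK} reduce matters to linear algebra.

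Several steps follow earlier patterns. The projection along the strong stable foliation is also the central object in \cite{RHW}. Producing smooth translations as limits of holonomies goes back to \cite{KaSp,KlSp}, and \cite{DZ} also uses Journ\'e's theorem to smooth the fibers of a factor. Unipotent elements such as the shear in \eqref{eqn:shear} need a separate argument. It uses polynomial drift in the style of Ratner \cite{Ra} and Margulis, and a nilpotent version of the Fernando--Kac subalgebra \cite{Fe}. Theorem \ref{thm:exotic} follows from Theorem \ref{thm:main}, smoothing theory, and the relation $\eta^4=0$.

\subsection*{Section outline}
Section \ref{sec:tame} contains the estimate and its first consequences. Section \ref{sec:holonomy} finds the smooth translations between leaves. Theorems \ref{thm:main}, \ref{thm:KS} and \ref{thm:product} are proved in Section \ref{sec:factors}, and Theorem \ref{thm:exotic} in Section \ref{sec:exotic}.

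\section{Tame maps between leaves}\label{sec:tame}

\subsection{Conventions and background}
We identify $M$ with $G/\Lambda$ as a topological space using $h$. The word \emph{smooth} always refers to the given structure on $M$. So $G$ acts on $M$ by homeomorphisms, and
\[\alpha(c)(ux)=\rho(c)(u)\,\alpha(c)x\qquad(c\in\Z^k,\ u\in G,\ x\in M)\]
for a homomorphism $\rho:\Z^k\to\mathrm{Aut}(G)$. A point is \emph{periodic} if its $\Z^k$-orbit is finite. The periodic points of an Anosov element have this property, so periodic points are dense. We take the base point $e\Lambda$ to be periodic, and write $\Gamma_p<\Z^k$ for the stabilizer of $p$.

Decompose the Lie algebra as $\fg=\bigoplus\fg_\chi$, where the eigenvalues of $\rho(c)$ on $\fg_\chi$ have modulus $e^{\chi(c)}$. The \emph{Lyapunov functionals} $\chi:\R^k\to\R$ are nonzero, and $[\fg_\chi,\fg_{\chi'}]\subset\fg_{\chi+\chi'}$. Their kernels are the \emph{walls}. A \emph{coarse class} $\mu$ is a Lyapunov functional up to positive multiples. It determines the subalgebra $\fg^\mu=\bigoplus_{t>0}\fg_{t\mu}$ and a connected subgroup $G^\mu$.

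A foliation has \emph{uniformly smooth leaves} if its plaques are smooth disks that vary continuously in the $C^\infty$ topology. A continuous map is \emph{uniformly smooth} along it if its restrictions to plaques are bounded in $C^\infty$. We use three standard results.

\smallskip\noindent\emph{Journ\'e's theorem} \cite{Jo}. A map that is uniformly smooth along two complementary transverse foliations with uniformly smooth leaves is smooth. Its $C^r$ bounds depend only on the given data, so the theorem also applies uniformly inside the leaves of a larger foliation.

\smallskip\noindent\emph{The Bochner--Montgomery theorem} \cite[Ch.\ V]{MZ}. A continuous action of a Lie group by smooth diffeomorphisms is a smooth action.

\smallskip\noindent\emph{Normal forms} \cite{GK}. Let $F$ be a smooth diffeomorphism of a manifold $W$, with a hyperbolic fixed point that attracts all of $W$. There are global smooth coordinates on $W$ in which all smooth diffeomorphisms commuting with $F$ are polynomials of uniformly bounded degree.

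\subsection{An a priori estimate}
Embed $M$ in a Euclidean space, and use this embedding to measure norms of maps into $M$.

\begin{lem}\label{lem:apriori}
Fix a diffeomorphism $f$ of $M$, a closed Euclidean ball $\mathbb B$, numbers $\theta,\beta\in(0,1)$, and constants $C_0,C_1,\dots$. Let $\phi_n:\mathbb B\to M$ and $e_n:\mathbb B\to\mathbb B$, $n\ge0$, be smooth maps with
\[f\circ\phi_n=\phi_{n+1}\circ e_n,\qquad\|De_n\|\le\theta,\qquad\|e_n\|_{C^r}\le C_r\ \ (r\ge1),\qquad\|\phi_n\|_{C^\beta}\le C_0.\]
If $\sup_n\|\phi_n\|_{C^r}$ is finite for every $r$, then it is bounded by a constant depending only on $r$ and the fixed data.
\end{lem}

\begin{proof}
Extend $f^{-1}$ to a compactly supported smooth self-map $F$ of the ambient space, so that $\phi_n=F\circ\phi_{n+1}\circ e_n$. It suffices to treat $r\ge2$ so large that $\|DF\|\theta^r\le\frac12$. Put $S=\sup_n\|\phi_n\|_{C^r}$; we may assume $S\ge1$. The interpolation inequality for H\"older norms \cite[Thm.\ A.5]{Ho} gives
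\[\|\phi_n\|_{C^j}\le C\,S^{(j-\beta)/(r-\beta)}\qquad(1\le j\le r).\]
Expand $D^r\phi_n$ by the chain rule. The term $DF\cdot D^r\phi_{n+1}(De_n,\dots,De_n)$ has norm at most $S/2$. Every other term is bounded by a constant times $\prod_{i=1}^l\|\phi_{n+1}\|_{C^{j_i}}$, where $j_i\ge1$, $\sum j_i\le r$, and either $l\ge2$ or $j_1<r$. Such a product is at most $CS^\kappa$ with $\kappa=(r-2\beta)/(r-\beta)<1$. The lower derivatives of $\phi_n$ satisfy the same bound. Hence $S\le S/2+CS^\kappa$. Since $S$ is finite, this bounds $S$.
\end{proof}

\subsection{Tame maps}
Call a connected $\rho$-invariant subgroup $H<G$ \emph{regular} if its orbits form a foliation with uniformly smooth leaves, and some $\alpha(a)$ uniformly contracts the tangent bundle $E^H$ of this foliation. Then $\rho(a)$ contracts $H$, so $H$ acts freely. The stable and unstable subgroups of an Anosov element are regular.

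Let $H$ be regular, and let $L$ be an endomorphism of $H$ that commutes with $\rho(\Z^k)$. For $x,y\in M$ define
\[\Phi^L_{x,y}:Hx\to Hy,\qquad ux\mapsto L(u)y.\]
These maps satisfy
\begin{equation}\label{eqn:equivariance}
\alpha(c)\circ\Phi^L_{x,y}=\Phi^L_{\alpha(c)x,\alpha(c)y}\circ\alpha(c).
\end{equation}
A family of them is \emph{bounded} if their restrictions to the leafwise unit balls about the base points are smooth and bounded in $C^\infty$. We call $\Phi^L_{x,y}$ \emph{tame} if the family $\{\Phi^L_{\alpha(c)x,\alpha(c)y}:c\in\Z^k\}$ is bounded.

\begin{lem}\label{lem:tame}
Let $H$ be regular.
\begin{enumerate}
\item[(a)] If $f=\alpha(a)$ contracts $E^H$ and $\{\Phi^L_{f^nx,f^ny}:n\ge0\}$ is bounded, then $\Phi^L_{x,y}$ is tame. Tame maps are smooth. On balls of a given radius, they have $C^\infty$ bounds that depend only on a bound for $L$.
\item[(b)] Tameness is a closed condition on $(x,y,L)$. Compositions of tame maps are tame, and the restriction of $\alpha(c)$ to a leaf is tame.
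\item[(c)] If $\Phi^L_{p,p}$ is smooth for all periodic $p$, then $\Phi^L_{x,x}$ is tame for all $x$.
\item[(d)] If $\rho(c)$ contracts $H$, then $\alpha(c)$ uniformly contracts $E^H$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\kappa_x$ be the leafwise exponential map on a small ball in $E^H_x$. After replacing $f$ by a power, Lemma \ref{lem:apriori} applies to
\[\phi_n=\Phi^L_{f^nx,f^ny}\circ\kappa_{f^nx},\qquad e_n=\kappa_{f^{n+1}x}^{-1}\circ f\circ\kappa_{f^nx}.\]
Indeed, $h$ is bi-H\"older, so the H\"older norm of $\phi_n$ is controlled by a bound for $L$. We obtain $C^\infty$ bounds that are independent of $x$ and $y$. By \eqref{eqn:equivariance} they extend to balls of any fixed radius. Also by \eqref{eqn:equivariance}, the hypothesis passes from $(x,y)$ to $(\alpha(c)x,\alpha(c)y)$ for each fixed $c$, and the resulting bounds do not depend on $c$.

(b) Closedness follows from (a) and the Arzel\`a--Ascoli theorem, and the claim about compositions follows from (a). The restriction of $\alpha(c)$ is $\Phi^{\rho(c)}_{x,\alpha(c)x}$, and these maps form a bounded family for fixed $c$.

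(c) At a periodic point the family in the definition of tameness is finite. Now use (b) and the density of periodic points.

(d) By (a) and (b), the maps $\alpha(nc)\circ\kappa_x$, $n\ge0$, are bounded in $C^2$. The diameters of their images tend to $0$ uniformly in $x$. By interpolation, so do their first derivatives.
\end{proof}

\subsection{Periodic leaves and splittings}
Let $H$ be regular and $p$ periodic. Apply the normal form theorem to a contracting element of $\Gamma_p$ on the leaf $Hp$. The span of the $\Gamma_p$-translates of the coordinates is a finite-dimensional space $\cP_p\subset C^\infty(Hp)$. We choose these spaces equivariantly along each periodic orbit, and define
\[\iota_p:H\to\cP_p^*,\qquad\iota_p(u)(\phi)=\phi(up).\]
The map $\iota_p$ is H\"older on bounded sets, and
\begin{equation}\label{eqn:iota}
\iota_{\alpha(c)p}\circ\rho(c)=\sigma(c)\circ\iota_p
\end{equation}
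for linear isomorphisms $\sigma(c)$, which restrict to a representation of $\Gamma_p$. Since $\cP_p$ contains global coordinates, we have the following criterion:
\begin{equation}\label{eqn:criterion}
\text{if $\iota_p\circ L=T\circ\iota_p$ for a linear map $T$, then $\Phi^L_{p,p}$ is smooth.}
\end{equation}

Now suppose $b\in\R^k$ satisfies $\chi(b)\le0$ for all Lyapunov functionals of $\fh$. Then $H=H^-\rtimes H^0$, where the factors correspond to $\chi(b)<0$ and $\chi(b)=0$. Let $\Pi:H\to H^0\subset H$ be the projection.

\begin{prop}\label{prop:split}
The map $\Phi^\Pi_{x,x}$ is tame for every $x$. The groups $H^-$ and $H^0$ are regular, and $E^H=E^{H^-}\oplus E^{H^0}$.
\end{prop}

\begin{proof}
Let $p$ be periodic. Split $\cP_p^*$ into the Lyapunov subspaces of $\sigma|_{\Gamma_p}$. Let $P$ be the projection onto the sum of those whose functional vanishes at $b$, along the others.

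For $n\in\Z$, approximate $nb$ by an element of $\Gamma_p$ and add $O(\log(2+|n|))$ copies of a contracting element. This gives $c_n=nb+o(|n|)$ in $\Gamma_p$ such that $\rho(c_n)$ is bounded on $\fh^0$ for all $n$, and is exponentially small on $\fh^-$ as $n\to+\infty$.

Write $u=u^-u^0$. By \eqref{eqn:iota}, the vectors $\sigma(c_n)\iota_p(u^0)$ are bounded as $n\to\pm\infty$. Hence $P\iota_p(u^0)=\iota_p(u^0)$. Since $\iota_p$ is H\"older on bounded sets, $\sigma(c_n)\big(\iota_p(u)-\iota_p(u^0)\big)$ decays exponentially as $n\to+\infty$. Hence $P$ kills $\iota_p(u)-\iota_p(u^0)$. Therefore $\iota_p\circ\Pi=P\circ\iota_p$, and the first claim follows from \eqref{eqn:criterion} and Lemma \ref{lem:tame}(c).

In the chart $\kappa_x$, the map $\Phi^\Pi_{x,x}$ becomes a smooth map $R$ with $R\circ R=R$ and $R(0)=0$. It depends continuously on $x$ in $C^\infty$. Let $Q=DR(0)$, a linear projection, and put
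\[\psi=Q\circ R+(1-Q)\circ(\id-R).\]
Then $D\psi(0)=\id$ and $\psi\circ R=Q\circ\psi$. So $\psi$ linearizes $R$ on a ball of uniform size. The image of $R$ and its fiber over $0$ are the plaques of $H^0x$ and $H^-x$. They are therefore smooth, complementary, and continuous in $x$.
\end{proof}

\begin{cor}\label{cor:coarse}
Every $G^\mu$ is regular, and $TM=\bigoplus_\mu E^\mu$, where $E^\mu=E^{G^\mu}$. Every $a\in\Z^k$ outside the walls acts by an Anosov diffeomorphism. A map that is uniformly smooth along the orbits of every $G^\mu$ is smooth.
\end{cor}

\begin{proof}
Suppose $H$ is regular and $\fh$ is a sum of at least two of the $\fg^\mu$. The functionals of $\fh$ span a pointed polyhedral cone, so some $b$ vanishes on one extremal ray and is negative on the rest of the cone. Proposition \ref{prop:split} then splits off one $G^\mu$. Starting from the stable and unstable subgroups of an Anosov element and repeating, we obtain the first claim. The second follows from Lemma \ref{lem:tame}(d). For the third, apply Journ\'e's theorem to these splittings in reverse order, and then to the stable and unstable foliations.
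\end{proof}

\section{Smooth translations between leaves}\label{sec:holonomy}

Fix a coarse class $\mu$ and put $H=G^\mu$. Write $x\sim y$ if the translations $\Phi^{\id}_{x,y}:Hx\to Hy$ and $\Phi^{\id}_{y,x}$ are both tame. By Lemma \ref{lem:tame}, this is a closed $\alpha$-invariant equivalence relation. Therefore
\[K^\mu=\{v\in G: vx\sim x\text{ for all }x\in M\}\]
is a closed $\rho$-invariant subgroup. The goal of this section is the following.

\begin{prop}\label{prop:K}
If $\ker\mu$ is spanned by one of the $\Delta_i$, then $G_i\subset K^\mu$. Otherwise $K^\mu=G$. In particular, $N\subset K^\mu$ in all cases.
\end{prop}

\subsection{Strong stable holonomy}
Let $\nu\ne\pm\mu$ be a coarse class. Choose $b\in\ker\mu$ on no other wall, with $\nu(b)<0$. Choose $a\in\Z^k$ with direction close to that of $b$ and with $\mu(a)<0$. By Corollary \ref{cor:coarse}, $f=\alpha(a)$ is Anosov. Its stable subgroup is $G^-\rtimes G^\mu$, where $G^-$ corresponds to the functionals with $\chi(b)<0$ and contains $G^\nu$. Apply Proposition \ref{prop:split} to this subgroup. For $v\in G^\nu$ and $u\in G^\mu$ we have
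\[\Phi^\Pi_{vx,vx}(ux)=\Pi(uv^{-1})\,vx=uvx=\Phi^{\id}_{x,vx}(ux).\]
Since $\rho(a)$ contracts $v$, the maps $\Phi^{\id}_{f^nx,f^n(vx)}$, $n\ge0$, form a bounded family. By Lemma \ref{lem:tame}(a), $\Phi^{\id}_{x,vx}$ is tame. Thus $G^\nu\subset K^\mu$.

The groups $G^\nu$ with $\nu\neq\pm\mu$ generate a normal subgroup $Z_0$, because the sum of their Lie algebras is stable under bracketing with $\fg^{\pm\mu}$. Let $Z$ be the identity component of the closed subgroup $\overline{Z_0\Lambda}$. It is rational. It is normalized by $\Lambda$, and hence is normal by Zariski density. Its orbits are the closures of the $Z_0$-orbits, so it is $\rho$-invariant and
\[Z\subset K^\mu.\]
If $Z=G$, Proposition \ref{prop:K} is proved. Assume from now on that $Z\ne G$.

All Lyapunov functionals of $\fg/\fz$ are nonzero multiples of $\mu$. For $c\in\Gamma_{e\Lambda}$ with $|\mu(c)|\le1$, the characteristic polynomial of $\rho(c)$ on $\fg/\fz$ is integral and has bounded roots. So there are only finitely many such polynomials, and $\mu(\Z^k)$ is discrete. Hence $\Delta=\Z^k\cap\ker\mu$ satisfies $\Z^k/\Delta\cong\Z$.

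The eigenvalues of all the $\rho(c)$ generate a finitely generated subgroup of $\C^*$. We can therefore choose a finite-index subgroup $\Delta'<\Delta$ that fixes $e\Lambda$, such that the eigenvalues of the elements of $\rho(\Delta')$ generate a torsion-free group. By Kronecker's theorem, $\Delta'$ acts unipotently on $\fg/\fz$. It remains to prove that $G_\Delta\subset K^\mu$.

\subsection{Polynomial drift}
A curve in a simply connected nilpotent group is \emph{polynomial} if its logarithm is.

\begin{lem}\label{lem:drift}
Let $U$ be an automorphism of a simply connected nilpotent group $J$. Let $V_0\subset V$ be connected $U$-invariant subgroups, with $V_0$ normal in $J$ and $U$ unipotent on $J/V_0$. Suppose that $U$ acts nontrivially on $V\backslash J$. Then there are $u_i\to e$, $T_i\to\infty$, and polynomial curves $\xi_i$ of bounded degree such that:
\begin{enumerate}
\item[(a)] $\xi_i(n)\in V\,U^n(u_i)$ for all $n\in\Z$;
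\item[(b)] the curves $s\mapsto\xi_i(T_is)$ converge to a polynomial curve $\gamma$ that satisfies $\gamma(0)=e$ and is not contained in $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Malcev coordinates \cite[\S1.2]{CG} give a polynomial map $\tau:\R^l\to J$ with $\tau(0)=e$, such that $(v,y)\mapsto v\tau(y)$ is a bijection $V\times\R^l\to J$ with polynomial inverse. The $y$-coordinate of $U^n(u)$ depends only on its image in $J/V_0$. It is therefore a polynomial $y(n,u)$ in $n$ and $\log u$, with $y(n,e)=0$.

The points $u$ for which $y(\cdot,u)$ is constant form a proper algebraic subset. Choose $u_i\to e$ outside it, and choose $T_i$ with $\max_{|t|\le T_i}|y(t,u_i)|=1$. Then $T_i\to\infty$. Along a subsequence, $y(T_is,u_i)$ converges to a nonzero polynomial that vanishes at $0$. Take $\xi_i(t)=\tau(y(t,u_i))$.
\end{proof}

\subsection{Unipotent elements}

\begin{prop}\label{prop:unipotent}
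For all $c\in\Delta'$ and $x\in M$, we have $x\sim\alpha(c)x$.
\end{prop}

\begin{proof}
Put $U=\rho(c)|_H$ and $V_0=H\cap Z$, so that $U$ is unipotent on $H/V_0$. Fix $f=\alpha(a)$ contracting $E^H$, such that $A=\rho(a)|_H$ has norm at most $\frac12$ on $\fh$. Call a polynomial curve $\gamma$ in $H$ \emph{good} if $\iota_p\circ\gamma$ is polynomial for every periodic $p$. By \eqref{eqn:iota}, goodness is preserved by $\rho(\Z^k)$.

\subsubsection*{Step 1 (right translates of good curves)}
\emph{If $\gamma$ is good and $p$ is periodic, there is an $r$ such that $s\mapsto\iota_p(\gamma(s)u)$ is a polynomial of degree less than $r$ for every $u\in H$.}

We may assume that $\gamma$ has degree $D\ge1$. Put $\gamma_n(s)=A^n\gamma(\lambda_ns)$, where $\lambda_n>0$ is chosen so that the norms of the nonconstant coefficients of $\log\gamma_n$ sum to $1$. Then
\[A\gamma_n(s)=\gamma_{n+1}(\lambda_ns/\lambda_{n+1}),\qquad\lambda_{n+1}/\lambda_n\ge2^{1/D}.\]
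For a periodic point $p'$, consider the curves $\phi_n(s)=\gamma_n(s)f^np'$ on $[-1,1]$. They are uniformly H\"older. In normal form coordinates on finitely many leaves they are bounded polynomials of bounded degree, so they are bounded in $C^\infty$. By Lemma \ref{lem:apriori}, the bounds do not depend on $p'$. By density of periodic points, the curves $s\mapsto\gamma_n(s)x$ are bounded in $C^\infty([-1,1])$ uniformly in $n$ and $x\in M$.

When $f^np=p$, equation \eqref{eqn:iota} gives
\[\iota_p(\gamma(s)u)=\sigma(na)^{-1}\iota_p\big(\gamma_n(s/\lambda_n)A^n(u)\big).\]
On $|s|\le\lambda_n$, the $r$-th derivative of the right side is $O(C^n\lambda_n^{-r})$, where the base $C$ depends only on $p$. For large $r$ this tends to $0$, which proves the claim.

\subsubsection*{Step 2 (good directions)}
Let $\fv$ be the set of $Y\in\fh$ for which $s\mapsto\exp(sY)$ is good. We show that $\fv$ is a subalgebra.

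Regard $\cP_p$ as a space of continuous functions on $H$, and let $\fh$ act on distributions by right-invariant vector fields. By Step 1, $Y\in\fv$ if and only if, for every $p$, some power of $Y$ annihilates $\cP_p$. Since $\ad Y$ is locally nilpotent on the enveloping algebra, this holds if and only if $Y$ is locally nilpotent on each module $\mathcal M_p$ generated by $\cP_p$.

For $X,Y\in\fv$, the operator $e^{tX}$ is invertible on $\mathcal M_p$ and conjugates $Y$ to $e^{t\ad X}Y$. So $e^{t\ad X}Y\in\fv$, and the span $\fv'$ of $\fv$ is a subalgebra. Apply the Poincar\'e--Birkhoff--Witt theorem to a basis of $\fv'$ taken from $\fv$. It shows that $\cP_p$ generates a finite-dimensional $\fv'$-module. By Lie's theorem this module is triangularizable over $\C$. The diagonal entries vanish on the basis, so all of $\fv'$ acts nilpotently. Hence $\fv'=\fv$.

Let $V=\exp\fv$, a $\rho$-invariant subgroup. The left $V$-translates of $\cP_p$ span a finite-dimensional $\Gamma_p$-invariant space $\cP'_p$ of continuous functions, on which $V$ acts unipotently. If $(\phi_j)$ is a basis of $\cP'_p$, there are vector-valued polynomials $Q_j$ on $V$ with
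\begin{equation}\label{eqn:polynomial}
\iota_p(vu)=\sum_jQ_j(v)\,\phi_j(u)\qquad(v\in V,\ u\in H).
\end{equation}

Moreover, $V_0\subset V$. Indeed, $V_0\subset K^\mu$ acts on $Hp$ by the diffeomorphisms $up\mapsto uwp$. By Bochner--Montgomery, $\iota_p|_{V_0}$ is smooth. The identity $\iota_p(w)=\sigma(na)^{-1}\iota_p(A^nw)$, for $f^np=p$, then shows that its derivatives of high order in exponential coordinates vanish.

\subsubsection*{Step 3 (good curves are tangent to $V$)}
\emph{Let $\gamma$ be a polynomial curve such that $v(s)\gamma(s)$ is good for every polynomial curve $v$ in $V$. Then $\gamma$ lies in a single coset $Vu$.}

Grade $\fh=\bigoplus_{t>0}\fh_t$, where the eigenvalues of $A$ on $\fh_t$ have modulus $e^{-t}$. We call $t$ the weight. The subalgebra $\fv$ is graded; choose a graded complement $\fw$. Let $\omega=\gamma'\gamma^{-1}$, a polynomial with values in $\fh$.

Multiplying $\gamma$ on the left by $\exp y(s)$, for a polynomial $y$ with values in $\fv\cap\fh_t$, changes $\omega$ by $y'$ plus terms of weight greater than $t$. Doing this for the weights in increasing order, we arrange that $\omega$ takes values in $\fw$. We must show that now $\omega=0$.

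If not, let $t$ be the largest weight that occurs in $\omega$. Choose $s_0$ at which the component $Y\in\fw\cap\fh_t$ of $\omega(s_0)$ is nonzero. Fix $p$, and take $r$ from Step 1. Differentiating $\phi(\gamma(s)u)$ at $s_0$ a total of $r$ times shows that $\cP_p$ is annihilated by a right-invariant differential operator
\[\mathcal D=\omega(s_0)^r+\big(\text{products of fewer than $r$ of }\omega(s_0),\omega'(s_0),\omega''(s_0),\dots\big).\]
The annihilator of $\cP_p$ is invariant under a power of $A$, so it is graded by weight. The component of $\mathcal D$ of weight $rt$ is $Y^r$. Thus a power of $Y$ annihilates each $\cP_p$, and $Y\in\fv$. This is a contradiction.

\subsubsection*{Step 4 ($U$ acts trivially on $V\backslash H$)}
Suppose not, and take $u_i,T_i,\xi_i,\gamma$ from Lemma \ref{lem:drift}. Let $v$ be a polynomial curve in $V$. We show that $v\gamma$ is good, which contradicts Step 3.

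Fix $p$, and choose $q\ge1$ with $qc\in\Gamma_p$. For $n\in q\Z$ put
\[F_i(n)=\iota_p\big(v(n/T_i)\,\xi_i(n)\big)=\iota_p\big(w_i(n)\,U^n(u_i)\big),\]
where $w_i(n)=v(n/T_i)\,\xi_i(n)\,U^n(u_i)^{-1}\in V$. By \eqref{eqn:polynomial}, $F_i(n)$ is a polynomial in $n$ and in the matrix entries of $U^n$ on $\fh$ and on $\cP'_p$. Its degree is bounded independently of $i$. So all the $F_i$ satisfy one linear recurrence. Writing $S$ for the shift by $q$, we can put it in the form
\[(S-1)^l\,W(S)F_i=0,\]
where $W$ is a polynomial with $W(1)=1$.

Each $W(S)F_i$ is thus a polynomial of degree less than $l$ on $q\Z$. Whenever $n_i/T_i\to s$, we have $(W(S)F_i)(n_i)\to\iota_p(v(s)\gamma(s))$. By Lagrange interpolation, the limit is a polynomial in $s$.

\subsubsection*{Step 5 (extracting a root)}
Fix $p$ and $q$ as above. By Step 4, $U^n(u)u^{-1}\in V$ for all $n\in\Z$ and $u\in H$. So \eqref{eqn:polynomial} gives
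\[\iota_p(U^nu)=\sum_jQ_j\big(U^n(u)u^{-1}\big)\,\phi_j(u).\]
As functions of $n\in\Z$, the components of the right side lie in a finite-dimensional space $\mathcal E$ that does not depend on $u$. Its elements have the form $\sum_\zeta R_\zeta(n)\zeta^n$, where the $R_\zeta$ are polynomials and the $\zeta$ are products of eigenvalues of $U$.

By the choice of $\Delta'$, distinct $\zeta$ have distinct $q$-th powers. Hence no nonzero element of $\mathcal E$ vanishes on $q\Z$. So there are finitely many constants $t_j$ with $F(1)=\sum_jt_jF(jq)$ for all $F\in\mathcal E$. This gives
\[\iota_p\circ U=\Big(\sum_jt_j\,\sigma(jqc)\Big)\circ\iota_p.\]
By \eqref{eqn:criterion} and Lemma \ref{lem:tame}(c), $\Phi^U_{x,x}$ is tame for every $x$. The same holds with $-c$ in place of $c$. Finally, $\Phi^{\id}_{x,\alpha(c)x}=\alpha(c)\circ\Phi^{U^{-1}}_{x,x}$ is tame, and so is its inverse by symmetry.
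\end{proof}

\subsection*{Proof of Proposition \ref{prop:K}}
Let $c\in\Delta'$ and $U=\rho(c)$, and let $V$ now be the identity component of $K^\mu$. Suppose $U$ acts nontrivially on $V\backslash G$. Apply Lemma \ref{lem:drift} with $V_0=Z$. Each point of the resulting curve is a limit $\gamma(s)=\lim v_iU^{n_i}(u_i)$ with $v_i\in V$ and $u_i\to e$.

Given $x\in M$, pass to a subsequence along which $x_i=\alpha(-n_ic)x$ converges to some $x_\infty$. By Proposition \ref{prop:unipotent},
\[x\sim x_i\qquad\text{and}\qquad v_iU^{n_i}(u_i)\,x=v_i\,\alpha(n_ic)(u_ix_i)\sim u_ix_i.\]
In the limit, $x\sim x_\infty\sim\gamma(s)x$. So $\gamma$ lies in $K^\mu$, and hence in $V$. This is a contradiction.

Therefore $K^\mu$ contains the subgroup $G'$ generated by $Z$ and all $\rho(c)(u)u^{-1}$ with $c\in\Delta'$ and $u\in G$. This subgroup is connected and normal. Its Lie algebra is the ideal generated by $\fz$ and the images of the maps $\rho(c)-1$, so it is rational and $\rho$-invariant. Since $\Delta'$ acts trivially on $G/G'\Lambda$, we conclude that $G_\Delta\subset G'\subset K^\mu$.\qed

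\section{Smooth factors (Proofs of Theorems \ref{thm:main}, \ref{thm:KS} and \ref{thm:product})}\label{sec:factors}

\subsection*{Proof of Theorem \ref{thm:main}(ii)}
Let $v\in N$, and let $\tilde x\in G$ lie over $x\in M$. On the lifted leaf $G^\mu\tilde x$, right translation by $v$ covers $\Phi^{\id}_{x,v'x}$, where $v'=\tilde xv\tilde x^{-1}\in N$. By Proposition \ref{prop:K} and Lemma \ref{lem:tame}(a), right translation by $v$ is uniformly smooth along the orbits of every $G^\mu$. It is smooth by Corollary \ref{cor:coarse}, and the action of $N$ is smooth by Bochner--Montgomery. This action is free, so its orbit maps are immersions. The components of the fibers of $\pi$ are the images of its orbits, and therefore $h$ is a diffeomorphism on each of them.\qed

\subsection*{Proof of Theorem \ref{thm:main}(i)}
Fix $i$, and let $\pm\mu$ be the coarse classes that vanish on $\Delta_i$. Both signs occur, since the action on $B_i$ is hyperbolic and preserves volume. Every other $G^\nu$ lies in $G_i$. Choose $b\in\ker\mu$ on no other wall. Choose an Anosov element $f=\alpha(a)$, with the direction of $a$ close to that of $b$ and $\mu(a)<0$. Its stable and unstable subgroups are
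\[G^s=G^-\rtimes G^\mu,\qquad G^u=G^+\rtimes G^{-\mu},\qquad\text{with }G^\pm\subset G_i.\]
We show that the equivalence relation
\[\mathcal R=\{(x,y)\in M\times M:\pi_i(x)=\pi_i(y)\}\]
is a smooth submanifold. Topologically, $\mathcal R$ is a nilmanifold on which $f\times f$ is a hyperbolic affine map.

\subsubsection*{The stable leaves of $\mathcal R$}
Put $V=G^\mu\cap G_i$. By Proposition \ref{prop:K} and Bochner--Montgomery, $V$ acts smoothly on each leaf $G^\mu x$ by $ux\mapsto uwx$. The action is free and proper, and its orbits are the fibers of $\pi_i$ on that leaf.

These actions are uniformly smooth. To see this, consider the maps
\[(Y,t)\mapsto\Phi^{\id}_{x,\exp(Y)x}(\kappa_xt)\]
on a small ball in $\fv\oplus E^\mu_x$. They are smooth and uniformly H\"older, and a power of $f$ intertwines them through contractions of the ball. Lemma \ref{lem:apriori} bounds them in $C^\infty$ uniformly over periodic $x$, and hence over all $x$. So they depend continuously on $x$ in $C^\infty$. By compactness, the quotient maps $\varpi_x:G^\mu x\to G^\mu x/V$ are submersions near $x$ with uniform bounds, in charts given by transversals to the orbit.

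Let $(x,y)\in\mathcal R$. Then $y\in G_ix$, so the translation $\Phi^{\id}_{y,x}:G^\mu y\to G^\mu x$ and its inverse are tame. This translation commutes with $\pi_i$. The stable leaf of $(x,y)$ in $\mathcal R$ is thus the set of $(x',y')\in G^sx\times G^sy$ with
\[\varpi_x\circ\Phi^\Pi_{x,x}(x')=\varpi_x\circ\Phi^{\id}_{y,x}\circ\Phi^\Pi_{y,y}(y').\]
By Proposition \ref{prop:split}, each side is a submersion near its base point, with uniform bounds. By the implicit function theorem, the stable leaves of $\mathcal R$ are uniformly smooth submanifolds of $M\times M$. Their tangent spaces project onto $E^s_x$. The same argument with $f^{-1}$, $-b$ and $-\mu$ treats the unstable leaves.

\subsubsection*{Smoothness of $\mathcal R$}
We use the argument for jointly integrable foliations from \cite{KlSa}. Work in a chart of $M\times M$ about $z\in\mathcal R$. Let $E$ be the direct sum of the tangent spaces at $z$ of its stable and unstable leaves in $\mathcal R$.

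Any two points of $\mathcal R$ near $z$ are joined by a short stable arc followed by a short unstable arc, and these arcs are nearly parallel to the two summands of $E$. So a linear projection onto $E$ is injective on a neighborhood of $z$ in $\mathcal R$. By invariance of domain, $\mathcal R$ is locally the graph of a function on an open subset of $E$. The two foliations of $\mathcal R$ project to transverse foliations with uniformly smooth leaves, and the function is uniformly smooth along both. It is smooth by Journ\'e's theorem.

\subsubsection*{The quotient}
So $\mathcal R$ is a closed submanifold, and its first projection to $M$ is a submersion. By Godement's criterion \cite[Part II, Ch.\ III]{Se}, $B_i=M/\mathcal R$ has a smooth structure for which $\pi_i$ is a submersion. Since $M$ is compact, $\pi_i$ is a fiber bundle. The action descends smoothly to $B_i$. The element $f$ descends to an Anosov diffeomorphism, because $\pi_i^*TB_i$ is the quotient of $TM$ by an invariant subbundle.

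Finally, $D\pi_i$ vanishes on $E^\nu$ for $\nu\neq\pm\mu$, so it maps $E^\mu\oplus E^{-\mu}$ onto $TB_i$. For $j\neq i$, the derivative $D\pi_j$ vanishes on $E^\mu\oplus E^{-\mu}$. Hence $\pi$ is a submersion, and so a fiber bundle.\qed

\subsection*{Proof of Theorem \ref{thm:KS}}
We begin with (ii). If $m>0$, then $\pi_1$ is a smooth rank-one factor by Theorem \ref{thm:main}. If $m=0$, there is a subgroup $\Z^2<\Z^k$ whose nonzero elements are all ergodic for Haar measure \cite[\S2.5]{RHW}. It meets every subgroup of corank at most one nontrivially, so there is not even a continuous rank-one factor. The three conditions (smooth factor, algebraic factor, continuous factor) are therefore equivalent. The last one is $C^1$-open, since $C^1$-close Anosov actions are topologically conjugate \cite[\S3.2]{DZ}.

For (i), pass to the cover given by the maximal normal nilpotent subgroup of $\pi_1M$. The stabilizer of a periodic point lifts to an Anosov action on this cover. If $m>0$ for the lifted action, Theorem \ref{thm:main}(i) gives a smooth rank-one factor. If $m=0$, then $h$ is a diffeomorphism by Theorem \ref{thm:main}(ii). Every deck transformation, and every lift of every $\alpha(c)$, commutes with some power of a lifted Anosov element. All these maps are therefore affine \cite{Wa}, and $h$ descends to the required conjugacy.\qed

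\subsection*{Proof of Theorem \ref{thm:product}}
Here $G=\fg=\R^d$, which we write additively. By semisimplicity, $\fn=N$ has an invariant rational complement $\fn'$. Let $T_0=\fg/(\fn'+\Lambda)$, and let $h_0:M\to T_0$ be the map induced by $h$. The action on $T_0$ has no rank-one factor, since the kernel of such a factor would contain both $\fn$ and $\fn'$. We claim that $h_0$ is smooth. By Corollary \ref{cor:coarse}, it suffices to show for each $\mu$ that the $\fn$-component of $u\in\fg^\mu$ is a uniformly smooth function of the point $u+x$.

By Theorem \ref{thm:main}(ii), the torus $N/(N\cap\Lambda)$ acts smoothly and freely on $M$. So the difference of two points in one orbit is a smooth function of the pair. This settles the case $\fg^\mu\subset\fn$.

Otherwise $\ker\mu$ is spanned by some $\Delta_i$. Let $c$ range over a finite-index subgroup of $\Delta_i$ that acts trivially on $B_i$. By Proposition \ref{prop:K}, the map
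\[\Phi^{\rho(c)}_{x,x}=\Phi^{\id}_{\alpha(c)x,x}\circ\alpha(c)\]
is tame. It displaces $u+x$ by $(\rho(c)-1)u\in\fg^\mu\cap\fg_i\subset\fn$. So $(\rho(c)-1)u$ is a uniformly smooth function of $u+x$.

The maps $\rho(c)-1$ kill $\fn'\cap\fg^\mu$, since they send it into $\fn'\cap\fn=0$. By minimality of $G_i$, their images on $\fg$ span $\fg_i$. By semisimplicity, they have no common kernel in $\fg_i\supset\fn$. The $\fn$-component of $u$ is therefore a linear function of finitely many of these displacements, which proves the claim.

Now $\pi$ is a submersion and $h_0$ is a local diffeomorphism on its fibers. Hence $(h_0,\pi)$ is a finite covering.\qed

\section{Exotic tori (Proof of Theorem \ref{thm:exotic})}\label{sec:exotic}

We recall what we need from smoothing theory \cite[Essays IV and V]{KS}. A homeomorphism $g$ from a smooth manifold to $T^n$ gives a stable vector bundle structure on the topological tangent bundle of $T^n$. Comparing it with the standard one gives a class $\theta(g)\in[T^n,\TopO]$. The space $\TopO$ is an infinite loop space under Whitney sum \cite{BV}, and $\pi_d(\TopO)\cong\Theta_d$ for $d\ge5$. The class $\theta$ is natural for coverings and additive for products. It vanishes for $n\le3$, where every homeomorphism is isotopic to a diffeomorphism.

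Let $\col:T^d\to S^d$ be the map of degree one. The standard homeomorphism $T^d\#\Sigma\to T^d$ has class $\col^*\Sigma$. For $d\ge5$, every self-homeomorphism of $T^d$ is pseudoisotopic to a linear map, by topological rigidity of $T^d\times[0,1]$ relative to its boundary \cite{HW,KS}. So every homeomorphism $T^d\#\Sigma\to T^d$ has class $\pm\col^*\Sigma$.

\begin{lem}\label{lem:indecomposable}
Let $d\ge7$ and $\Sigma\in\Theta_d$. Suppose that $T^d\#\Sigma$ smoothly covers $M_1\times M_2$, where each $M_j$ is a smooth manifold homeomorphic to a torus of dimension $d_j>0$. Then $\Sigma=0$.
\end{lem}

\begin{proof}
After replacing the $M_j$ by finite covers, we may assume that both projections from $T^d\#\Sigma$ are surjective on fundamental groups. Choose homeomorphisms $M_j\to T^{d_j}$, with classes $\theta_j$. Lift their product to a homeomorphism $T^d\#\Sigma\to T^d$. We obtain
\begin{equation}\label{eqn:classes}
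\pm\col^*\Sigma=p_1^*\theta_1+p_2^*\theta_2,
\end{equation}
where each $p_j:T^d\to T^{d_j}$ is a surjective homomorphism with connected kernel. Each $p_j$ separately is a coordinate projection in a suitable basis.

An invariant framing of $T^d$ defines a fundamental class $[T^d]\in\pi_d^s(T^d_+)$, which up to sign is independent of the basis. Pairing with it gives a homomorphism $[T^d,\TopO]\to\Theta_d$ that sends $\col^*\Sigma$ to $\pm\Sigma$. The invariantly framed circle represents $\eta\in\pi_1^s$, so
\[(p_j)_*[T^d]=\pm\eta^{d-d_j}\cdot[T^{d_j}].\]
If $d_1,d_2\ge4$, these classes vanish because $\eta^4=0$. Then \eqref{eqn:classes} gives $\Sigma=0$.

Otherwise, say $d_1\le3$, so that $\theta_1=0$. Restrict \eqref{eqn:classes} to a section of $p_2$. This is a proper subtorus, on which $\col$ is null-homotopic, so $\theta_2=0$. Hence $\col^*\Sigma=0$, and again $\Sigma=0$.
\end{proof}

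\subsection*{Proof of Theorem \ref{thm:exotic}}
Apply Theorem \ref{thm:main} to an Anosov action on $M=T^d\#\Sigma$.

Suppose $N\ne0$. Then a circle subgroup of $N/(N\cap\Lambda)$ acts smoothly and freely on $M$. The quotient $M'$ is a smooth manifold homeomorphic to $T^{d-1}$. The principal bundle $M\to M'$ is topologically trivial, so it is smoothly trivial. Thus $M\cong M'\times S^1$, contradicting Lemma \ref{lem:indecomposable}.

So $N=0$, and $\pi:M\to B_1\times\dots\times B_m$ is a smooth finite covering. Each $B_i$ is homeomorphic to a torus of positive dimension, so Lemma \ref{lem:indecomposable} forces $m=1$. Then $G_1=N=0$. This means that a finite-index subgroup of $\Delta_1$ acts trivially on $M$, and therefore the image of $\alpha$ is virtually cyclic.\qed

\end{document}
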